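# Inference on Treatment Effects Beyond Square-Root Sparsity: The Minimax Rate with an Unknown Design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belloni, Chernozhukov and Hansen (2013) obtain uniformly valid inference on the average treatment effect with $p$ controls when the outcome and propensity models are $s$-sparse and $s\log p=o(\sqrt n)$. We show that for $p=O(n)$, root-$n$ inference remains possible up to $s=n^{2/3-o(1)}$, with a sub-Gaussian design whose covariance is unknown and unstructured. For $p\ge(1+c)n$ the exponent $2/3$ cannot be improved. For polynomial $p\ge n^{1+c}$ and $s\le n^{1-c}$ we determine the minimax rate up to a factor $n^{o(1)}$. It is
$$
\frac1{\sqrt n}+\frac1n\min\Big\{s,\ \sqrt p\,\Big(1+\frac{s^{3/2}}n\Big)\Big\}.
$$
The same results hold in the partially linear model. The estimator is explicit, but we do not know how to compute it in polynomial time.

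## 1. Intuition for Inverting the Design Along Sparse Directions

This section is informal and ignores logarithms. Suppose the outcome regression and the propensity score both have $s$-sparse coefficients, estimated with errors $u$ and $v$ of length $\sqrt{s/n}$. The leading bias of the doubly robust estimator is $u'\Sigma v$, where $\Sigma$ is a weighted Gram matrix of the controls. This bias has order $s/n$, which explains the condition $s\ll\sqrt n$ in Theorem 1 of Belloni, Chernozhukov and Hansen (2013), henceforth BCH.

Later work allows one model to be less sparse when the other is sparser. See Chernozhukov et al. (2018), Athey, Imbens and Wager (2018), Bradic, Wager and Zhu (2019), Bradic et al. (2019) and Wang and Shah (2024). Liu, Wang and Wang (2023) need only the smaller of the two sparsity levels to be $o(\sqrt n/\log p)$, and they propose this as the minimal condition. When the two levels are equal, these conditions all return to $s\ll\sqrt n$. The lower bound of order $s/n$ that Cai and Guo (2017) prove for a regression coefficient assumes $s\le p^\gamma$ with $\gamma<1/2$. It therefore leaves the range $s>\sqrt p$ open.

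The vectors $\Sigma u$ and $\Sigma v$ can be estimated by averaging residuals times controls. Let $\hat b$ and $\hat c$ be two such independent averages, and let $A$ be a fixed matrix. Then $\hat b'A\hat c$ has mean $u'\Sigma A\Sigma v$ and noise of order $\|A\|_F/n$. The choice $A=\Sigma^{-1}$ gives the second-order correction of Robins et al. (2008), which removes the bias and adds noise $\sqrt p/n$.

The obstacle is that $\Sigma^{-1}$ cannot be estimated when $p>n$. Chetverikov, Sørensen and Tsyvinski (2026) use the same correction with a nodewise Lasso, and assume that the rows of their estimated inverse have bounded $\ell_1$ norm. Verzelen and Gassiat (2018) obtain the rate $(s\wedge\sqrt p)/n$ for the explained variance when $\Sigma$ is known or structured. With neither sparsity nor structure, Lu (2026) shows that the root-$n$ rate is unattainable for proportional $p>n$.

The inverse is more than we need. Since $u$ and $v$ are sparse, it suffices that $\Sigma A\Sigma$ and $\Sigma$ agree on sparse vectors. For a fixed $A$ with eigenvalues of moderate size, their difference can be estimated on all sparse unit vectors at once, with error $\sqrt{ps}/n$. Lemma 1 shows that one can also *find* an $A$ for which the difference is this small. The remaining bias is
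$$
\frac sn\cdot\frac{\sqrt{ps}}n=\frac{\sqrt p}n\cdot\frac{s^{3/2}}n ,
$$
which is below the noise when $s\ll n^{2/3}$. Lemma 2 shows that no method avoids this term. For $p\ge n^{1+c}$ the result is as follows.

| Regime | Minimax rate |
|---|---|
| $s\le\sqrt p$ | $n^{-1/2}+s/n$ |
| $\sqrt p\le s\le n^{2/3}$ | $\sqrt p/n$ |
| $n^{2/3}\le s\le n^2/p$ | $s^{3/2}\sqrt p/n^2$ |
| $s\ge n^2/p$ | $n^{-1/2}+s/n$ |

The exponent $2/3$ also appears in Mackey, Syrgkanis and Zadik (2018), for a different reason. They use a non-Gaussian treatment residual that is independent of the controls, which rules out a binary treatment with a varying propensity score.

Several of our tools have precedents. Javanmard and Montanari (2014) define an approximate inverse through constraints. The lower bound uses moment matching, as in Lepski, Nemirovski and Spokoiny (1999) and, for an unknown covariance, Kong and Valiant (2018). It also uses the coordinate resampling of Stein's method (Chatterjee, 2008).

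## 2. Results for the Average Treatment Effect

### 2.1. The model and the estimator

We observe i.i.d. copies of $(y,d,x)$, with $d\in\{0,1\}$ and $x\in\mathbb R^p$. Put $g(d,x)=\mathrm E[y\mid d,x]$ and $m(x)=\mathrm E[d\mid x]$. The target is
$$
\alpha_0=\mathrm E[g(1,x)-g(0,x)].
$$
The link $\Lambda$ is either logistic or the identity.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_{\psi_2}$, $\|\cdot\|_{\psi_1}$ for the sub-Gaussian and sub-exponential norms. Set $\bar p=p\vee n$ and
$$
\|B\|_{(s)}=\max\{u'Bv:\ |u|=|v|=1,\ \|u\|_0\vee\|v\|_0\le2s\}.
$$
Fix $\kappa\ge10$ and let $2\le s\le p\le n^\kappa$. Unless stated otherwise, constants in $\lesssim$ depend only on $\kappa$. The symbol $\ell_n$ stands for $\exp(C\sqrt{\log n})=n^{o(1)}$, where $C$ depends only on $\kappa$ and may increase from one occurrence to the next.

**Condition SD (P). Sparsity and Design.** *(i) We have $g(j,x)=x'\beta_j+r_j(x)$ for $j=0,1$, and $m(x)=\Lambda(x'\beta_m)+r_m(x)$. Each of $\beta_0,\beta_1,\beta_m$ has at most $s$ nonzero entries and length at most $\kappa$. Each of $r_0,r_1,r_m$ has $L^2(\mathrm P)$ norm at most $\bar r\le1$. (ii) Almost surely $1/\kappa\le m(x)\le1-1/\kappa$ and $\mathrm{Var}(y\mid d,x)\ge1/\kappa$. Also $\|y\|_{\psi_2}\le\kappa$. (iii) Every unit vector $u$ satisfies $\mathrm E(x'u)^2\ge1/\kappa$ and $\|x'u\|_{\psi_2}\le\kappa$.*

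Let $\mathbf P_n$ be the set of such laws. Neither $\mathrm E[xx']$ nor its inverse is assumed known or sparse.

**Lemma 1 (An Inverse Along Sparse Directions).** *Let $z\in\mathbb R^p$ and $\Sigma=\mathrm E[zz']$. Suppose $\bar\kappa^{-1}I\preceq\Sigma\preceq\bar\kappa I$ and $\|z'u\|_{\psi_2}\le\bar\kappa$ for unit $u$, where $\bar\kappa\ge1$ depends only on $\kappa$. Let $s\le n/\ell_n$. From $\lfloor n/5\rfloor$ copies of $z$ one can construct a symmetric matrix $A$ such that, for large $n$ and with probability at least $1-1/n$,*
$$
\|A\|_F\lesssim\sqrt p,\qquad \|A\|\le\ell_n\sqrt{\bar p/n},\qquad \|\Sigma-\Sigma A\Sigma\|_{(s)}\le\ell_n\sqrt{\bar p s}/n .
$$

Split the sample into five folds of size $n_0=\lfloor n/5\rfloor$. Write $\mathbb E_k$ and $\mathbb V_k$ for the sample mean and variance on fold $k$. Put $d_1=d$ and $d_0=1-d$, and likewise $m_1=m$ and $m_0=1-m$.

*Fold 1.* Let $\mathcal N$ be a $1/n$-net of $\{\|\beta\|_0\le s,\ |\beta|\le\kappa\}$, contained in that set, with $\log|\mathcal N|\lesssim s\log n$. Let $\hat\beta_j$ minimize $\mathbb E_1[d_j(y-x'\beta)^2]$ over $\mathcal N$, and let $\hat\beta_m$ minimize $\mathbb E_1[(d-\Lambda(x'\beta))^2]$ over $\mathcal N$. Any $s$-sparse estimators satisfying (2) below would serve equally well.

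Let $\hat m$ be $\Lambda(x'\hat\beta_m)$ clipped to $[1/(2\kappa),1-1/(2\kappa)]$, and put $\hat m_1=\hat m$, $\hat m_0=1-\hat m$. Define
$$
e_j=\frac{d_j(y-x'\hat\beta_j)}{\hat m_j},\qquad f_j=\frac{d_j}{\hat m_j}-1,\qquad \psi_j=x'\hat\beta_j+e_j .
$$
Let $w_j=1-\hat m_j$ for the logistic link and $w_j=1/\hat m_j$ for the identity link.

*Fold 2.* Apply Lemma 1 to $z=\sqrt{w_j}\,x$ to obtain $A_j$, for $j=0,1$.

*Fold 3.* Put $\hat c_j=\mathbb E_3[f_jx]$ and $h_j=A_j\hat c_j$.

*Folds 4 and 5.* With $\psi=\psi_1-\psi_0$ and $\chi=w_1e_1x'h_1-w_0e_0x'h_0$, put
$$
\check\alpha=\mathbb E_5[\psi]-\mathbb E_4[\chi],\qquad \hat\sigma_n^2=(\mathbb V_5[\psi]+\mathbb V_4[\chi])/n_0 .
$$
Let $\sigma_n^2$ be the variance of $\check\alpha$ conditional on folds 1–3.

### 2.2. Main results

**Theorem 1 (Uniform Inference Beyond Square-Root Sparsity).** *Suppose $p\le n^{4/3}$ and*
$$
\ell_n\Big(\frac{s^{3/2}}n+\bar r\sqrt s+\bar r^2\sqrt n\Big)\to0. \tag{1}
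$$
*(1) Along any sequence $\mathrm P\in\mathbf P_n$,*
$$
\sigma_n^{-1}(\check\alpha-\alpha_0)\rightsquigarrow N(0,1),
$$
*and $\sigma_n\asymp\sqrt{\bar p}/n$ with probability tending to one. In particular, $\sigma_n\asymp n^{-1/2}$ when $p=O(n)$. (2) We have $\hat\sigma_n/\sigma_n\to_{\mathrm P}1$. (3) If $z_\xi$ is the upper $\xi/2$ quantile of $N(0,1)$, then*
$$
\sup_{\mathrm P\in\mathbf P_n}\big|\mathrm P(|\check\alpha-\alpha_0|\le z_\xi\hat\sigma_n)-(1-\xi)\big|\to0 .
$$

Only an upper bound on the sparsity is needed to run the procedure. At $s=\sqrt n$, condition (1) allows approximation errors up to $n^{-1/4}/\ell_n$, essentially as in BCH. At larger $s$ it requires smaller ones.

To state optimality, take the logistic link and $\bar r=0$, and define
$$
R_n=\inf\Big\{r:\ \inf_{\hat\alpha}\sup_{\mathrm P\in\mathbf P_n}\mathrm P(|\hat\alpha-\alpha_0|>r)\le\tfrac1{10}\Big\},\qquad
\rho_n=\frac1{\sqrt n}+\frac1n\min\Big\{s,\sqrt p\Big(1+\frac{s^{3/2}}n\Big)\Big\}.
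$$

**Theorem 2 (Minimax Rate).** *Fix $c>0$ and suppose $s\le n^{1-c}$.*

*(1) If $p\ge n^{1+c}$, then for every $\eta>0$ and all large $n$,*
$$
n^{-\eta}\rho_n\le R_n\le\ell_n\rho_n .
$$

*(2) Suppose $(1+c)n\le p\le n/c$. If $\ell_ns^{3/2}/n\to0$, then $R_n\asymp n^{-1/2}$. If $s\ge n^{2/3+c}$, then $\sqrt n\,R_n\to\infty$.*

Thus the condition proposed by Liu, Wang and Wang is not necessary when $p\asymp n$. The lower bounds hold already for constant treatment effects and $\|\mathrm E[xx']-I\|\to0$.

These results have four limitations.

- Condition SD(iii) restricts all directions, whereas BCH assume bounded entries and restrict only sparse directions.
- We do not claim semiparametric efficiency. When $s\log p=o(\sqrt n)$, the estimator of BCH should be preferred.
- The construction in Lemma 1 solves convex programs with exponentially many constraints.
- We determine neither the factor $n^{o(1)}$ nor the exact rate for $p\asymp n$ and $s>n^{2/3}$.

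### 2.3. Proof of Theorem 1

We use Bernstein's inequality in the following form (Vershynin, 2018, Section 2.8). An average of $k$ i.i.d. variables with $\psi_1$ norm at most $B$ is within $CB(\sqrt{t/k}+t/k)$ of its mean with probability at least $1-2e^{-t}$. Put
$$
\epsilon=\sqrt{s\log n/n}+\bar r,\qquad M=\ell_n\sqrt{\bar p/n}.
$$
Steps 1 and 2 require only $s\le n/\ell_n$.

**Step 1. (First stage.)** We show that with probability $1-o(1)$,
$$
|\hat\beta_0-\beta_0|+|\hat\beta_1-\beta_1|+|\hat\beta_m-\beta_m|\lesssim\epsilon. \tag{2}
$$
Consider any one of the three problems, with true coefficient $\beta^*$. Let $L_\beta$ be the loss at $\beta$ minus the loss at $\beta^*$, and put $\delta=\beta-\beta^*$. Then $\|L_\beta\|_{\psi_1}\lesssim|\delta|$ and
$$
c|\delta|^2-C\bar r|\delta|\le\mathrm EL_\beta\le C|\delta|^2+C\bar r|\delta| .
$$
For the logistic link, the lower bound follows by restricting to the event $|x'\beta|\vee|x'\beta^*|\le T$. For a large constant $T$, Cauchy–Schwarz shows that this event carries at least half of $\mathrm E(x'\delta)^2$.

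Bernstein's inequality and a union bound give $|\mathbb E_1L_\beta-\mathrm EL_\beta|\lesssim\epsilon|\delta|$ for all $\beta\in\mathcal N$, with probability $1-o(1)$. Comparing the minimizer with the net point nearest to $\beta^*$ gives (2).

From now on we condition on folds 1 and 2, and assume (2) and the conclusions of Lemma 1.

**Step 2. (Bias.)** Fix $j$ and put
$$
u=\beta_j-\hat\beta_j,\quad v=(2j-1)(\beta_m-\hat\beta_m),\quad \Sigma=\mathrm E[w_jxx'],\quad \varphi=\frac{m_j-\hat m_j}{\hat m_j}.
$$
The function $\varphi$ is bounded, and
$$
|\varphi|\lesssim|x'v|+|r_m|,\qquad|\varphi-w_jx'v|\lesssim(x'v)^2+|r_m| .
$$
The first bound holds because clipping moves the estimate toward $m$. The second is Taylor's formula where no clipping occurs. Where clipping occurs, $|x'v|+|r_m|\ge1/(2\kappa)$, and the second bound follows from the first.

We have $\mathrm E[f_j\mid x]=\varphi$ and $\mathrm E[e_j\mid x]=(1+\varphi)(x'u+r_j)$. Put $b_j=\mathrm E[w_je_jx]$ and $c_j=\mathrm E[f_jx]$. Hölder's inequality and SD(iii) give
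$$
|b_j-\Sigma u|+|c_j-\Sigma v|\lesssim\epsilon^2+\bar r,
$$
$$
\mathrm E\psi_j-\mathrm Eg(j,x)=\mathrm E[\varphi\,(x'u+r_j)]=u'\Sigma v+O(\epsilon(\epsilon^2+\bar r)). \tag{3}
$$
Both $u$ and $v$ are $2s$-sparse, so Lemma 1 gives $|u'(\Sigma-\Sigma A_j\Sigma)v|\lesssim M\epsilon^3$. Therefore
$$
|\mathrm E\psi_j-\mathrm Eg(j,x)-b_j'A_jc_j|\lesssim M\epsilon(\epsilon^2+\bar r).
$$
Moreover $\mathrm{Cov}(f_jx)\preceq CI$, so $b_j'A_j(\hat c_j-c_j)=O_{\mathrm P}(M\epsilon/\sqrt n)$. Writing $\bar\alpha$ for the mean of $\check\alpha$ given folds 1–3, we obtain
$$
\bar\alpha-\alpha_0=O_{\mathrm P}\big(M\epsilon(\epsilon^2+\bar r+n^{-1/2})\big). \tag{4}
$$

Given folds 1–3, the $L^4$ norms of $\psi$ and $\chi$ are $O(1)$ and $O(|h_0|+|h_1|)$. Conditioning further on $(d,x)$ and using SD(ii)–(iii) gives lower bounds of the same orders for their standard deviations. Hence
$$
n\sigma_n^2\asymp1+|h_0|^2+|h_1|^2,\qquad \mathrm E|h_j|^2\lesssim M^2\epsilon^2+p/n. \tag{5}
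$$

**Step 3. (Size of the standard error.)** Under (1) and $p\le n^{4/3}$, we have $\ell_n\epsilon\to0$ and $\|\Sigma-\Sigma A_j\Sigma\|_{(s)}\to0$. The second fact gives $\mathrm{tr}(\Sigma A_j\Sigma)\gtrsim p$, so $\|A_j\|_F^2\asymp p$.

Write $h_j=A_jc_j+Z/\sqrt{n_0}$. Here $|A_jc_j|\lesssim M\epsilon=o(\sqrt{\bar p/n})$. The matrix $V=\mathrm{Cov}(f_jx)$ dominates $\mathrm E[\mathrm{Var}(f_j\mid x)xx']\succeq cI$, so
$$
\mathrm E|Z|^2=\mathrm{tr}(A_jVA_j)\asymp p .
$$
Minkowski's inequality in an eigenbasis of $A_j$ gives $\mathrm E|A_j(f_jx-c_j)|^4\lesssim\|A_j\|_F^4$. Thus
$$
\mathrm{Var}(|Z|^2)\lesssim\|A_j\|_F^4/n+\|A_j\|^2\|A_j\|_F^2=o(\bar p^2).
$$
By (5), $\sigma_n\asymp\sqrt{\bar p}/n$ with probability tending to one.

**Step 4. (Conclusion.)** By (1) and (4), $\bar\alpha-\alpha_0=o_{\mathrm P}(\sqrt{\bar p}/n)$. Given folds 1–3, $\check\alpha-\bar\alpha$ is a sum of independent centered variables. The moment bounds in Step 2 make its Lyapunov ratio $O(n^{-1/2})$, which proves claim (1). The same bounds and Chebyshev's inequality prove claim (2). Claim (3) follows by applying the first two claims along a sequence that nearly attains the supremum. ∎

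### 2.4. Proof of Theorem 2

The lower bound goes through a Gaussian experiment. In it one observes independent vectors in $\mathbb R^{p-1}$,
$$
Z_0\sim N(\Gamma\beta,\Gamma),\qquad Z_1,\dots,Z_n\sim N(0,\Gamma),
$$
and the parameter of interest is $q=\beta'\Gamma\beta$.

Call a sequence $\Delta$ *hidden* if there are two priors on $(\beta,\Gamma)$ with the following properties.

- Under each prior, with probability $1-o(1)$, we have $\|\beta\|_0\le s-1$, $|\beta|^2\le s$ and $\|\Gamma-I\|=o(1)$.
- The two mixture laws of the data are within total variation distance $1/4+o(1)$.
- For some $q_0$, with probability $1-o(1)$, we have $q\le q_0$ under the first prior and $q\ge q_0+\Delta$ under the second.

**Lemma 2 (Indistinguishable Priors).** *Fix $c,\eta>0$ and an integer $k\ge1$. Suppose $p\ge(1+c)n$ and $s\le n^{1-c}$, and put*
$$
\Delta=\min\Big\{n^{-\eta}s\min\Big(1,\frac{\sqrt{ps}}n\Big),\ \frac{\sqrt p}{25k}\Big(\frac pn\Big)^{k/2}\Big\}.
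$$
*If $\Delta\ge\sqrt p$, then $\Delta$ is hidden.*

**Step 1. (Upper bounds.)** For $p\ge n$ and $\bar r=0$, (4) and (5) give
$$
\check\alpha-\alpha_0=O_{\mathrm P}\Big(\ell_n\frac{\sqrt p}n\Big(1+\frac{s^{3/2}}n\Big)\Big).
$$
By (3), the uncorrected estimator $\mathbb E_5[\psi]$ has error $O_{\mathrm P}(n^{-1/2}+s\log n/n)$. Both bounds are uniform over $\mathbf P_n$, and the better of the two proves the upper bound in (1). The upper bound in (2) follows from Theorem 1.

**Step 2. (A hidden $\Delta$ gives $R_n\ge\Delta/(7n)$.)** Put
$$
\mu=\frac{\Gamma\beta}{2\sqrt n},\qquad \bar q=\frac q{4n},\qquad b=\frac{\Gamma^{-1}\mu}{1+\bar q}.
$$
Let $d$ be a fair coin and $y$ an independent $N(0,1)$ variable. Put $\omega=y+2d-1$, draw $z\mid y,d\sim N(\omega\mu,\Gamma)$, and set $x=(1,z')'$. Gaussian conditioning gives
$$
m(x)=\Lambda(2b'z),\qquad g(d,x)=b'z-(2d-1)\frac{\bar q}{1+\bar q},\qquad\mathrm{Var}(y\mid d,x)=\frac1{1+\bar q}.
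$$
The vector $b$ has the same support as $\beta$, and $\alpha_0=-2q/(4n+q)$.

Since $|b|^2\lesssim n^{-c}$, the event $|b'z|\le1/2$ has probability $1-o(1/n)$. Conditioning the law on this event leaves $m$, $g$ and $\alpha_0$ unchanged, and changes the law of the sample by $o(1)$ in total variation. The conditioned law satisfies Condition SD for large $n$.

The unconditioned sample can be simulated from the Gaussian experiment. Draw the $(y_i,d_i)$ first. With probability $1-o(1)$ we have $\sum_i\omega_i^2\le4n$. On this event, choose an $n\times(n+1)$ matrix $O$ with orthonormal rows and initial column $(\omega_i/(2\sqrt n))_i$. The vectors $z_i=\sum_{j=0}^nO_{ij}Z_j$ are then independent $N(\omega_i\mu,\Gamma)$.

The two priors separate $\alpha_0$ by at least $\Delta/(3n)$. An estimator accurate to $\Delta/(7n)$ with probability $9/10$ would therefore give a test with total error at most $1/5+o(1)$. This contradicts the total variation bound.

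**Step 3. (Two standard bounds.)** Let $x$ consist of a constant and independent standard normal variables, let $d$ be a fair coin, and let $y=\alpha d+N(0,1)$. Comparing $\alpha=0$ with $\alpha=1/(2\sqrt n)$ gives $R_n\gtrsim n^{-1/2}$.

Next let $\Gamma=I$ and $s_0=\lfloor(s\wedge\sqrt p)/2\rfloor$. Form $s_0$ disjoint groups of $s_0$ coordinates each. Compare $\beta=0$ with the prior that places $\pm1/2$ on one uniformly chosen coordinate of each group, with independent fair signs. The chi-square divergence is
$$
\Big(1+\frac{\cosh(1/4)-1}{s_0}\Big)^{s_0}-1<0.04 .
$$
Hence $s_0/4$ is hidden, and $R_n\gtrsim(s\wedge\sqrt p)/n$.

**Step 4. (Conclusion.)** For claim (1), choose $k$ so large that the first term in Lemma 2 is the minimum. If $\Delta\ge\sqrt p$, then Step 2 gives $R_n\gtrsim\Delta/n$. Otherwise $\Delta\le s\wedge\sqrt p$, and Step 3 gives the same bound. Together with Step 3, this yields $R_n\gtrsim n^{-\eta}\rho_n$ for every $\eta>0$.

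For claim (2), take $\eta=c$ and $s\ge n^{2/3+c}$. The first term in Lemma 2 is at least $n^{1/2+c/2}$, so the second term is the minimum. For every large $k$ we get
$$
\liminf_n\sqrt n\,R_n\ge\frac{(1+c)^{k/2}}{175k}.
$$
Now let $k\to\infty$. ∎

## 3. Deferred Proofs: Proof of Lemma 1

The construction is a descent on a quadratic objective minimized at $\Sigma^{-1}$. It alternates a gradient step, which uses only sparse directions, with a Galerkin step, which keeps the operator norm under control.

Put $N=\lceil e^{\sqrt{\log n}}\rceil$ and $J=\lceil3(\kappa+2)\sqrt{\log n}\rceil$. Divide the observations into $4JN+1$ batches of equal size $n_b\ge n/\ell_n$. Each time $\hat\Sigma$ and $\tilde\Sigma$ appear in a new operation, they are the Gram matrices of two unused batches. Put $\eta=\sqrt{s\log n/n_b}$.

**Step 1. (Concentration.)** Let $A$ be a fixed symmetric matrix with $\|A\|+\|A\|_F/\sqrt{n_b}\le M$. Let $u,v$ be fixed unit vectors and $1\le t\le n_b$. We claim that, with probability at least $1-8pe^{-t}$,
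$$
|u'(\hat\Sigma-\Sigma)v|\lesssim\sqrt{t/n_b},\qquad|u'(\hat\Sigma A\tilde\Sigma-\Sigma A\Sigma)v|\lesssim M\sqrt{t/n_b}. \tag{6}
$$
The first bound is Bernstein's inequality. The quantity in the second equals
$$
u'(\hat\Sigma-\Sigma)A\tilde\Sigma v+u'\Sigma A(\tilde\Sigma-\Sigma)v .
$$
By independence, it suffices to show that $|A\tilde\Sigma v|\lesssim M$.

Order the eigenvalues of $A$ by decreasing modulus and group them in blocks of size $n_b$. Let $\Pi_i$ be the spectral projection of block $i$, and $a_i$ the largest modulus in it. Then
$$
\sum_ia_i^2\le\|A\|^2+\|A\|_F^2/n_b\le M^2 .
$$
Bernstein's inequality on a $1/4$-net of at most $9^{n_b}$ points gives $|\Pi_i\tilde\Sigma v|\lesssim1$ with probability at least $1-2e^{-n_b}$. Hence $|A\tilde\Sigma v|^2\le\sum_ia_i^2|\Pi_i\tilde\Sigma v|^2\lesssim M^2$, which proves (6).

We apply (6) on $1/4$-nets in two ways. Taking $t=Cs\log n$ gives
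$$
\|\hat\Sigma-\Sigma\|_{(s)}\lesssim\eta,\qquad\|\hat\Sigma A\tilde\Sigma-\Sigma A\Sigma\|_{(s)}\lesssim M\eta. \tag{7}
$$
If $W$ is fixed and has $O(n_b/N^2)$ orthonormal columns, taking $t=Cn_b/N^2$ gives
$$
\|W'(\hat\Sigma-\Sigma)W\|\lesssim1/N,\qquad\|W'(\hat\Sigma A\tilde\Sigma-\Sigma A\Sigma)W\|\lesssim M/N. \tag{8}
$$
Each statement fails with probability at most $n^{-3}$. We use them $O(JN)$ times, conditionally on earlier batches, and assume they hold every time. If an operation below is undefined, we return $A=0$.

**Step 2. (One round.)** Let $B$ be a known symmetric matrix with $\|B\|\le M$ and $\|B\|_F\le F\le M\sqrt{n_b}/N$. We construct symmetric matrices $A$ and $B^+$ such that
$$
\begin{gathered}
\|A\|\vee\|B^+\|\le C_1M,\qquad\|A\|_F\le C_1F,\qquad\|B^+\|_F\le C_1F/\sqrt N,\\
\|B-\Sigma A\Sigma-B^+\|_{(s)}\le C_1M\eta .
\end{gathered} \tag{9}
$$
Start from $A_0=0$ and put $\tau=\bar\kappa^{-2}$. For $l=0,\dots,N-1$, perform two operations.

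(a) Let $U_l$ be the symmetric matrix of least Frobenius norm satisfying
$$
\|U\|\le C_2M,\qquad\|B-\hat\Sigma A_l\tilde\Sigma-U\|_{(s)}\le C_2M\eta .
$$

(b) Let the columns of $W$ be an orthonormal basis for the eigenspaces of $A_l+\tau U_l$ with eigenvalues of modulus greater than $M$. Let $A^\circ$ be $A_l+\tau U_l$ with those eigenvalues set to zero. Put $A_{l+1}=A^\circ+W\hat DW'$, where $\hat D$ is the symmetric part of
$$
(W'\hat\Sigma W)^{-1}\,W'(B-\hat\Sigma A^\circ\tilde\Sigma)W\,(W'\hat\Sigma W)^{-1}.
$$

Return the pair $(A,B^+)=(A_l,U_l)$ for which $\|U_l\|_F$ is smallest.

To analyze the round, define
$$
\mathcal E(A)=\|\Sigma^{1/2}A\Sigma^{1/2}-\Sigma^{-1/2}B\Sigma^{-1/2}\|_F^2 .
$$
Then $\mathcal E(0)\le\bar\kappa^2F^2$. Also, $\mathcal E(A)\le(\bar\kappa^2+1)F^2$ implies $\|A\|_F\le3\bar\kappa^2F$. With $C_3=2+\bar\kappa^2+\bar\kappa^4$, we prove by induction that $\|A_l\|\le C_3M$ and
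$$
\mathcal E(A_{l+1})\le\mathcal E(A_l)-\tau\|U_l\|_F^2+CF^2/N^2. \tag{10}
$$
For large $n$, the inequalities (10) for earlier indices give $\mathcal E(A_l)\le(\bar\kappa^2+1)F^2$.

Choose $C_2$ large in terms of $C_3$. By (7), the residual $G=B-\Sigma A_l\Sigma$ is feasible in (a). Since $U_l$ is the projection of zero onto a convex set containing $G$, we have $\langle G,U_l\rangle\ge\|U_l\|_F^2$. Therefore
$$
\mathcal E(A_l+\tau U_l)\le\mathcal E(A_l)-2\tau\langle G,U_l\rangle+\tau^2\bar\kappa^2\|U_l\|_F^2\le\mathcal E(A_l)-\tau\|U_l\|_F^2 .
$$
In particular $\|A_l+\tau U_l\|_F\le3\bar\kappa^2F$. So $W$ has $r\lesssim F^2/M^2\le n_b/N^2$ columns.

Let $D$ be defined like $\hat D$, with $\Sigma$ in place of both sample matrices. It minimizes $\mathcal E(A^\circ+WDW')$ over an affine family that contains $A_l+\tau U_l$. Since $\|A^\circ\|\le M$, we have $\|D\|\le(\bar\kappa^2+\bar\kappa^4)M$. By (8), $\|\hat D-D\|\lesssim M/N$. This proves $\|A_{l+1}\|\le C_3M$. By Pythagoras,
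$$
\mathcal E(A_{l+1})\le\mathcal E(A_l+\tau U_l)+\bar\kappa^2r\|\hat D-D\|^2,
$$
which proves (10).

Summing (10) gives $\min_l\|U_l\|_F^2\lesssim F^2/N$. Both $U_l$ and $G$ are feasible in (a), so $\|G-U_l\|_{(s)}\le2C_2M\eta$. This proves (9).

**Step 3. (Iteration.)** Let $B_1$ be the symmetric matrix of least Frobenius norm with $\|B_1\|\le\bar\kappa$ and $\|\hat\Sigma-B_1\|_{(s)}\le C\eta$. By (7), $\Sigma$ is feasible. Put
$$
F_1=\bar\kappa\sqrt p,\qquad M_1=\bar\kappa\max(1,N\sqrt{p/n_b}).
$$
For $j=1,\dots,J$, apply Step 2 to $(B_j,F_j,M_j)$ to obtain $(A^{(j)},B_{j+1})$. Then set $F_{j+1}=C_1F_j/\sqrt N$ and $M_{j+1}=C_1M_j$. The hypothesis $F_j\le M_j\sqrt{n_b}/N$ is preserved.

For large $n$ we have $F_{J+1}\le F_1N^{-J/3}\le1/n$ and $M_{J+1}\le\ell_n\sqrt{\bar p/n}$. Put $A=\sum_jA^{(j)}$. The two norm bounds in the lemma follow by summing (9). The third bound follows from (9) and the identity
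$$
\Sigma-\Sigma A\Sigma=(\Sigma-B_1)+\sum_{j\le J}\big(B_j-\Sigma A^{(j)}\Sigma-B_{j+1}\big)+B_{J+1}. \qquad ∎
$$

## 4. Deferred Proofs: Proof of Lemma 2

The prior is a sum of finitely many independent components, each coupling a sparse vector to a dense one. We show that changing the amplitude of one component multiplies the characteristic function of the data by a polynomial, up to a negligible error. We then move all amplitudes together so that these polynomials nearly cancel while $q$ changes.

Notation is local to this section, and constants may depend on $k$ and $\eta$.

**Step 0. (The priors.)** Put $\varrho=n^{-\eta/(k+5)}$, and fix an integer $K\ge k+3$ with $\varrho^K\le n^{-2}$. An integer $D\ge K$, depending only on $K$, will be specified in Step 3. Put $L=(D+1)^3$.

Replace $s$ by $\lfloor(s-1)/L\rfloor$, and replace $p$ by the largest multiple of the new $s$ not exceeding $p-1$. The remaining coordinates are independent standard normal noise. For large $n$ we now have $s\le n\le p$ and $s=o(p)$. With $t_0=\varrho^2\min(1,\sqrt{ps}/n)$,
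$$
\sqrt p\le\Delta\le\min\Big\{st_0\varrho^{k+2},\ \frac{\sqrt p}{20k}\Big(\frac pn\Big)^{k/2}\Big\}. \tag{11}
$$

Divide the coordinates into $s$ equal groups. Let $v$ be the random unit vector that has the entry $\pm s^{-1/2}$ at one uniformly chosen coordinate of each group, with all choices and fair signs independent. Then $\mathrm E[vv']=I/p$.

For $l\le L$, take independent copies $v_l$ of $v$ and independent vectors $h_l\sim N(0,I/p)$. Given numbers $a_l\asymp\varrho$, $\gamma_l\asymp\varrho$ and $t_l=\theta_l^2\asymp t_0$, set
$$
\beta=\sqrt s\sum_la_lv_l,\qquad\Gamma=I+\sum_l\big[\theta_l(v_lh_l'+h_lv_l')+\gamma_lh_lh_l'\big].
$$
Completing squares gives
$$
\Gamma\succeq\Big(1-\sum_lt_l/\gamma_l\Big)I=(1-O(\varrho))I, \tag{12}
$$
whenever all $|v_l|\le1$. The requirements on $\|\beta\|_0$, $|\beta|$ and $\|\Gamma-I\|$ hold with probability $1-o(1)$.

Inner products between distinct vectors among the $v_l$ and $h_l$ have second moment $1/p$. Hence, with $\nu=\sqrt s\sum_la_l(v_l+\theta_lh_l)$,
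$$
q=s\sum_la_l^2+O_{\mathrm P}(s/\sqrt p),\qquad|\Gamma\beta-\nu|=O_{\mathrm P}(\sqrt{s/p}). \tag{13}
$$
We may therefore replace the mean of $Z_0$ by $\nu$, at a cost $o(1)$ in total variation.

Let $\xi_0,\dots,\xi_n\in\mathbb R^p$ be the Fourier variables, and put $Q=\sum_{i=0}^n\xi_i\xi_i'$. Given the latent vectors, the characteristic function of the data is $\phi=\exp(-\tfrac12\mathrm{tr}\,Q+\sum_lH_l)$. Dropping the index $l$,
$$
H=\mathrm i\sqrt s\,a\,\xi_0'v+z'h-\tfrac\gamma2h'Qh,\qquad z=\theta(\mathrm i\sqrt s\,a\,\xi_0-Qv).
$$
Primes denote transposition without conjugation. The mixture has characteristic function $\bar\phi=\mathrm E\phi$.

**Step 1. (Estimates for polynomials.)** For a polynomial $P$ in the variables $\xi_{ij}$, let $\|P\|_c$ be the Euclidean norm of its coefficients. For a vector of polynomials, put $\|Y\|_c^2=\sum_j\|Y_j\|_c^2$. Write $\|f\|_{TV}$ for the total variation norm of the complex measure with Fourier transform $f$. All polynomials below have degree bounded in terms of $K$. We use three facts.

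**(P1)** $\|P_1P_2\|_c\lesssim\|P_1\|_c\|P_2\|_c$.

**(P2)** Suppose the variables are divided into classes, and every monomial of $P_\iota$ contains a variable from class $\iota$. Then $\|\sum_\iota P_\iota\|_c^2\lesssim\sum_\iota\|P_\iota\|_c^2$.

Both follow from Cauchy–Schwarz. A monomial has boundedly many factorizations and meets boundedly many classes.

**(P3)** Let $\phi$ be a Gaussian characteristic function with covariance at least $\lambda I$, and let $P=\sum_\alpha P_\alpha\xi^\alpha$ be homogeneous of degree $r$. Then
$$
\|P\phi\|_{TV}\le\lambda^{-r/2}\Big(\sum_\alpha\alpha!\,|P_\alpha|^2\Big)^{1/2}.
$$
For $N(0,\lambda I)$ this follows from Cauchy–Schwarz and the orthogonality of Hermite polynomials. The general case follows by convolution. By (12), we thus have $\|P\phi\|_{TV}\lesssim\|P\|_c$ for our $\phi$ and for its mixtures.

Call $\{\xi_{ij}:0\le i\le n\}$ column $j$. We have $\|Q_{jl}\|_c=\sqrt{n+1}$, and every monomial of $Q_{jl}$ meets columns $j$ and $l$. By (P1) and (P2),
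$$
\|(QY)_j\|_c\lesssim\sqrt n\,\|Y\|_c,\qquad\|QY\|_c\lesssim\sqrt{np}\,\|Y\|_c\le p\|Y\|_c. \tag{14}
$$

**Step 2. (Integrating out the dense vector.)** Fix one component. For $|v|\le1$, let $\Phi(v)$ be the average of $\phi$ over all latent vectors except this component's $v$. Put
$$
R=\sum_{w<K}(-\gamma Q/p)^w,\qquad\mathcal H(v)=\mathrm i\sqrt s\,a\,\xi_0'v+\frac1{2p}z'Rz .
$$
Note that $\mathcal H$ is a polynomial in $(a,t,\gamma)$.

Gaussian integration by parts gives $\mathrm E_h[he^H]=p^{-1}\mathrm E_h[(z-\gamma Qh)e^H]$. Iterating $K$ times,
$$
\mathrm E_h[he^H]=p^{-1}Rz\,\mathrm E_he^H+\mathrm E_h[(-\gamma Q/p)^Kh\,e^H].
$$
Let $\partial$ denote differentiation in $a$ or in a coordinate of $v$. Then
$$
\partial\Phi-(\partial\mathcal H)\Phi=\mathrm E\big[(\partial z)'(-\gamma Q/p)^Kh\;\phi\ \big|\ v\big].
$$
By (P2) and (14), the polynomial multiplying $\phi$ has norm $O(\sqrt n\,\varrho^K|h|)$. So for every polynomial $P$,
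$$
\|P\,(\partial\Phi-(\partial\mathcal H)\Phi)\|_{TV}\lesssim\sqrt n\,\varrho^K\|P\|_c. \tag{15}
$$

We also have $\|z\|_c\lesssim\theta\sqrt{np}$. This gives $\|\partial_a\mathcal H\|_c\lesssim\sqrt s$ and
$$
\|\partial_{v_j}\mathcal H\|_c=\Big\|\mathrm i\sqrt s\,a\,\xi_{0j}-\frac\theta p(QRz)_j\Big\|_c\lesssim\sqrt s\,a+\frac{tn}{\sqrt p}\lesssim\varrho\sqrt s. \tag{16}
$$
The last inequality is where we use $t_0\le\varrho^2\sqrt{ps}/n$. Every monomial of $\partial_{v_j}\mathcal H$ meets column $j$.

**Step 3. (Integrating out the sparse vector.)** Let $v^g$ be $v$ with group $g$ resampled, and put $\delta_g=\mathcal H(v^g)-\mathcal H(v)$. The vector $v^g-v$ has at most two nonzero entries, each $O(s^{-1/2})$. By (16), $\|\delta_g\|_c\lesssim\varrho$, and every monomial of $\delta_g$ meets a column of group $g$.

Let $T(X)=\sum_{w<K}X^w/w!$. We claim that
$$
\|P\,(\Phi(v^g)-T(\delta_g)\Phi(v))\|_{TV}\lesssim\sqrt n\,\varrho^K\|P\|_c. \tag{17}
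$$
To see this, let $v_\tau$ run along the segment from $v$ to $v^g$, and put $X=\mathcal H(v^g)-\mathcal H(v_\tau)$. With dots denoting derivatives in $\tau$,
$$
\frac d{d\tau}\big[T(X)\Phi(v_\tau)\big]=T(X)(\dot\Phi-\dot{\mathcal H}\Phi)+\frac{X^{K-1}}{(K-1)!}\dot{\mathcal H}\Phi .
$$
Bound the first term by (15) and the second by (16) and (P3). Integrating over $\tau\in[0,1]$ gives (17).

Now let $O=O(v)$ be a polynomial in $\xi$ whose coefficients depend on $v$, and put $\|O\|_*^2=\mathrm E\|O\|_c^2$. Revealing the groups one at a time, write $O-\mathrm EO=\sum_gO_g$ as a sum of martingale differences. Then $\sum_g\|O_g\|_*^2\le\|O\|_*^2$ and $\mathrm E[O_g(v^g)\mid v]=0$. Since $v^g$ has the same law as $v$,
$$
\mathrm E[O_g(v)\Phi(v)]=\mathrm E\big[O_g(v^g)\,(\Phi(v^g)-\Phi(v))\big].
$$
Define the linear operator
$$
(\mathcal TO)(v)=\sum_g\mathrm E\big[O_g(v^g)\,(T(\delta_g)-1)\ \big|\ v\big].
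$$
Summing (17) over the $s$ groups gives
$$
\big\|\mathrm E[O\Phi]-\mathrm E[O]\,\bar\phi-\mathrm E[(\mathcal TO)\Phi]\big\|_{TV}\lesssim n\varrho^K\|O\|_*. \tag{18}
$$

Every monomial in the $g$th term of $\mathcal TO$ meets a column of group $g$. Hence (P1), (P2) and Jensen's inequality give the contraction
$$
\|\mathcal TO\|_*^2\lesssim\varrho^2\sum_g\|O_g\|_*^2\le\varrho^2\|O\|_*^2 .
$$
Apply (18) $K$ times, starting from $O=\partial_a\mathcal H$, and use (15). We obtain
$$
\|\partial_{a_l}\bar\phi-G(a_l,t_l,\gamma_l)\,\bar\phi\|_{TV}\lesssim n^{3/2}\varrho^K=o(1),\qquad G=\sum_{w<K}\mathrm E[\mathcal T^w\partial_a\mathcal H]. \tag{19}
$$
The function $G$ is the same for every component. It is a polynomial in $(a,t,\gamma)$ whose coefficients are polynomials in $\xi$. Let $D\ge K$ bound its degree in each of $a,t,\gamma$. This bound depends only on $K$.

**Step 4. (The low-order coefficients.)** Let $G_1(t,\gamma)$ be the coefficient of $a$ in $G$. We claim that
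$$
G_1(t,\gamma)=-\frac sp\Big[|\xi_0|^2+t\,\xi_0'(I-Q/p)^2R\,\xi_0\Big]+t\,\mathcal R(\gamma)+(\text{terms divisible by }t^2), \tag{20}
$$
where $\|\mathcal R(\gamma)\|_c\lesssim1$ for $0\le\gamma\le1$.

Fix $n,\xi,\gamma$ and let $(a,t)\to0$. Then $\delta_g$ and $\mathcal T$ are $O(|a|+|t|)$. Repeating Step 3 pointwise, with $e^{\mathcal H}$ in place of $\Phi$, shows that
$$
G=\partial_a\log\mathrm Ee^{\mathcal H}+O((|a|+|t|)^K).
$$
Write $\mathcal H=a\mathcal A+t(\mathcal B_0+a\mathcal B_1+a^2\mathcal B_2)$. With $J=QRQ$,
$$
\mathcal A=\mathrm i\sqrt s\,\xi_0'v,\quad\mathcal B_0=\frac{v'Jv}{2p},\quad\mathcal B_1=-\frac{\mathrm i\sqrt s}p\xi_0'RQv,\quad\mathcal B_2=-\frac s{2p}\xi_0'R\xi_0 .
$$
In $\log\mathrm Ee^{\mathcal H}$, the coefficient of $a^2$ is $\frac12\mathrm E\mathcal A^2=-s|\xi_0|^2/(2p)$. The coefficient of $a^2t$ is
$$
\mathcal B_2+\mathrm E[\mathcal A\mathcal B_1]+\tfrac12\mathrm{Cov}(\mathcal A^2,\mathcal B_0)
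=-\frac s{2p}\xi_0'R\xi_0+\frac s{p^2}\xi_0'RQ\xi_0-\frac s{4p}\mathrm{Cov}\big((\xi_0'v)^2,v'Jv\big).
$$
Write $j\sim l$ when $j$ and $l$ lie in the same group, including the case $j=l$. Independence and symmetry of the groups give
$$
\mathrm{Cov}\big((\xi_0'v)^2,v'Jv\big)=\frac2{p^2}\xi_0'J\xi_0+\frac1{sp}\sum_j\xi_{0j}^2J_{jj}-\frac1{p^2}\sum_{j\sim l}\big(2\xi_{0j}J_{jl}\xi_{0l}+\xi_{0j}^2J_{ll}\big).
$$
By (14), $\|J_{jl}\|_c\lesssim n\sqrt p$. Applying (P2) to the sums over $j$, the last two terms have norm $O(n/s)$. Their contribution to $\mathcal R$ is therefore $O(n/p)$. The remaining terms combine to give (20).

**Step 5. (Moving the amplitudes.)** Assign $D+1$ components to each point of the grid
$$
(t,\gamma)\in t_0\{1,\dots,D+1\}\times\varrho\{1,\dots,D+1\}.
$$
Put $\delta_0=\Delta/(s\varrho^2)$, so that $\delta_0\le t_0\varrho^k$ by (11). Choose real weights $\sigma_{t,\gamma}$ on the grid such that
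$$
\sum\sigma_{t,\gamma}=\delta_0,\qquad\sum\sigma_{t,\gamma}\,t\gamma^w=(-1)^{w+1}(w+1)\delta_0\quad(0\le w<k),
$$
and such that $\sum\sigma_{t,\gamma}t^u\gamma^w=0$ for all other $0\le u,w\le D$. This is a product of two Vandermonde systems. Its solution satisfies $|\sigma_{t,\gamma}|\lesssim\delta_0/(t_0\varrho^{k-1})\le\varrho$.

By the inverse function theorem, there is a smooth curve $(b_1(u),\dots,b_{D+1}(u))$, defined for $u$ near zero, with $b_i(0)=i$ and
$$
\sum_i\dot b_i\,b_i^{\,r}=1\{r=1\}\qquad(0\le r\le D).
$$
For $\tau\in[0,1]$, give the components at $(t,\gamma)$ the amplitudes $\varrho\,b_i(\tau\sigma_{t,\gamma})$. Our two priors are those at $\tau=0$ and $\tau=1$.

Between the two priors, $s\sum_la_l^2$ increases by $2s\varrho^2\delta_0=2\Delta$. Since $s/\sqrt p=o(\Delta)$, (13) gives the required separation of $q$.

By (19) and the choice of the curve,
$$
\frac{d\bar\phi}{d\tau}=\varrho^2\sum\sigma_{t,\gamma}G_1(t,\gamma)\,\bar\phi+o(1)
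$$
in total variation norm, uniformly in $\tau$. Substitute (20) and use the identity
$$
1-(1-X)^2\sum_{w<k}(w+1)X^w=(k+1)X^k-kX^{k+1}.
$$
The terms containing $\mathcal R$ contribute $O(t_0)$, so
$$
\frac{d\bar\phi}{d\tau}=-\frac\Delta p\,\xi_0'\big[(k+1)(Q/p)^k-k(Q/p)^{k+1}\big]\xi_0\;\bar\phi+o(1). \tag{21}
$$

**Step 6. (The remaining term.)** For fixed $r\ge1$,
$$
\xi_0'Q^r\xi_0=\sum\xi_{0j_0}\,\xi_{i_1j_0}\xi_{i_1j_1}\cdots\xi_{i_rj_{r-1}}\xi_{i_rj_r}\,\xi_{0j_r},
$$
where the sum runs over $p^{r+1}(n+1)^r$ index tuples. In all but a fraction $O(1/n)$ of them, the $j$'s are distinct and the $i$'s are distinct and nonzero. These tuples give multilinear monomials, and each such monomial occurs exactly twice. The other tuples give each monomial a bounded number of times. By (P3) and (12),
$$
\|\xi_0'(Q/p)^r\xi_0\,\bar\phi\|_{TV}\le(\sqrt2+o(1))\sqrt p\,(n/p)^{r/2}.
$$
Together with (11), this bounds the norm of (21) by $\sqrt2\,(2k+1)/(20k)+o(1)$, which is less than $1/4$ for large $n$. Integrating over $\tau$ shows that $\Delta$ is hidden. ∎

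## 5. Extension: The Partially Linear Model

Consider the model
$$
y=\alpha_0d+g(x)+\zeta,\qquad d=m(x)+\varsigma,\qquad\mathrm E[\zeta\mid d,x]=0,\quad\mathrm E[\varsigma\mid x]=0,
$$
with a real-valued treatment. Suppose $g=x'\beta_g+r_g$ and $m=x'\beta_m+r_m$ satisfy the bounds in SD(i), and that SD(iii) holds. In place of SD(ii), suppose that $|\alpha_0|$, $\|y\|_{\psi_2}$ and $\|d\|_{\psi_2}$ are at most $\kappa$, and that both conditional error variances are at least $1/\kappa$.

On fold 1, regress $d$ and $y$ on $x$ as in Section 2.1, using sparsity $2s$ and radius $\kappa+\kappa^2$ for $y$. Call the coefficients $\hat\beta_m$ and $\hat\beta_y$, and the residuals $\tilde d$ and $\tilde y$. On fold 2, obtain $A$ from Lemma 1 with $z=x$ and $2s$ in place of $s$. Put $h=A\,\mathbb E_3[\tilde dx]$, and define
$$
\hat H=\mathbb E_5[\tilde d^2]-\mathbb E_4[\tilde d\,x'h],\qquad\check\alpha=\frac{\mathbb E_5[\tilde y\tilde d]-\mathbb E_4[\tilde y\,x'h]}{\hat H}.
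$$
With $\hat e=\tilde y-\check\alpha\tilde d$, put
$$
\hat\sigma_n^2=\frac{\mathbb V_5[\hat e\tilde d]+\mathbb V_4[\hat e\,x'h]}{n_0\hat H^2}.
$$

**Theorem 3 (Partially Linear Model).** *Under the growth conditions of Theorem 1, we have $\hat\sigma_n^{-1}(\check\alpha-\alpha_0)\rightsquigarrow N(0,1)$ uniformly over this model, and $\hat\sigma_n\asymp\sqrt{\bar p}/n$ with probability tending to one. Theorem 2 also holds for this model.*

*Proof.* Step 1. (Upper bounds.) Put
$$
e=\tilde y-\alpha_0\tilde d=\zeta+x'u+r_g,\qquad u=\beta_g-\hat\beta_y+\alpha_0\hat\beta_m,\qquad v=\beta_m-\hat\beta_m .
$$
The vectors $u$ and $v$ are $4s$-sparse, and they have length $O(\epsilon)$ by the argument for (2). We have
$$
\hat H(\check\alpha-\alpha_0)=\mathbb E_5[e\tilde d]-\mathbb E_4[e\,x'h].
$$
With $\Sigma=\mathrm E[xx']$,
$$
\mathrm E[e\tilde d]=u'\Sigma v+O(\epsilon\bar r),\qquad|\mathrm E[ex]-\Sigma u|+|\mathrm E[\tilde dx]-\Sigma v|\lesssim\bar r .
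$$
These relations replace (3). The rest of Section 2.3 then applies to $\hat H(\check\alpha-\alpha_0)$, with $\psi=e\tilde d$, $\chi=e\,x'h$ and $f=\tilde d$.

The same calculation with $\tilde d$ in place of $e$ shows that $\hat H-\mathrm E\varsigma^2$ obeys the same error bound, so it tends to zero whenever that bound does. Replacing $e$ by $\hat e$ changes the variance estimate by a factor $1+o_{\mathrm P}(1)$. Taking $A=0$ gives the error $O_{\mathrm P}(n^{-1/2}+s\log n/n)$ when $\bar r=0$.

Step 2. (Lower bounds.) In Step 2 of Section 2.4, let $\omega$ and $y$ be independent $N(0,1)$ variables, let $z\mid\omega,y\sim N(\omega\mu,\Gamma)$, and put $d=\omega+y$. Then
$$
m(x)=b'z,\qquad g(x)=-\alpha_0b'z,\qquad\alpha_0=\frac{4n+q}{8n+q}.
$$
The same simulation shows that a hidden $\Delta$ gives $R_n\gtrsim\Delta/n$, with an absolute constant. Steps 3 and 4 of Section 2.4 are unchanged. ∎
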